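\documentclass[10pt]{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks,linkcolor=blue,citecolor=cyan]{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cH}{\mathcal H}\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}\newcommand{\cY}{\mathcal Y}\newcommand{\cZ}{\mathcal Z}
\newcommand{\fB}{\mathfrak B}\newcommand{\bV}{\mathbf V}\newcommand{\bT}{\mathbf T}
\newcommand{\bk}{\mathbf k}\newcommand{\bt}{\mathbf t}\newcommand{\CF}{\mathbf 1}
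\newcommand{\FF}{\mathbb F}\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}
\newcommand{\U}{\mathrm U}\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Int}{\mathrm{Int}}\newcommand{\Err}{\mathrm{Err}}
\newcommand{\inv}{\mathrm{inv}}\newcommand{\gr}{\mathrm{gr}}\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ord}{\operatorname{ord}}\newcommand{\avg}{\operatorname*{avg}}
\newcommand{\Lt}{\otimes^{\mathbb L}}\newcommand{\hor}[1]{[\![#1]\!]}

\begin{document}

\title{\textbf{Arithmetic fundamental lemmas for spherical Hecke algebras of
unitary groups: the Bessel and Fourier--Jacobi cases}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the arithmetic fundamental lemma for the whole spherical Hecke algebra
of $\U_{n-1}\times\U_n$, conjectured by Li, Rapoport and Zhang, for all $n$ and
all unramified quadratic extensions of $p$-adic fields with $p$ odd. We also
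prove its Fourier--Jacobi version for $\U_n\times\U_n$. Both conjectures were
open for $n\geq3$. The main ingredients are a formula for the intersection of
an arbitrary CM point with the Kudla--Rapoport divisors, and a vanishing theorem
for functions invariant under a Fourier transform and a family of reflections.
For the unit element, we obtain a local proof of the arithmetic fundamental lemma.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}\label{sec1}

The relative trace formulae of Jacquet--Rallis \cite{JR11} and Liu \cite{Liu14}
rest on a fundamental lemma with two halves: an equality of orbital integrals
for the split hermitian space, and a vanishing statement for the non-split one.
The arithmetic fundamental lemma (AFL), proposed by W.~Zhang \cite{Zh12} for
$\U_{n-1}\times\U_n$ and by Liu \cite{Liu21} for $\U_n\times\U_n$, identifies the
derivative of the vanishing integral with an intersection number on a
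Rapoport--Zink space. It is the basic local identity behind the arithmetic
Gan--Gross--Prasad conjectures. Liu stated his Bessel fundamental lemma for
spherical Hecke functions, and Li, Rapoport and Zhang \cite{LRZ24} conjectured
that the AFL too holds for the whole spherical Hecke algebra. In this paper, we
prove their conjecture and its Fourier--Jacobi counterpart.

\medskip
\textbf{Notations.} Let $p$ be odd, $F/\QQ_p$ finite with uniformizer $\varpi$
and residue cardinality $q$, and $E/F$ the unramified quadratic extension, with
character $\eta$. Let $\breve E$ be the completed maximal unramified extension,
$\breve O$ its ring of integers, $\FF$ its residue field, and $C$ a completed
algebraic closure. We normalize $v(\varpi)=1$ and $|\varpi|=q^{-1}$.

Hermitian forms are linear in the first variable, and $h(x)=(x,x)$. A hermitian
space is \emph{split} if it has a self-dual lattice. Lattices are
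$O_E$-lattices, and $[L:L']\in\ZZ$ is their relative length. We write
$\inv(L,L')=(\mu_1\geq\dots\geq\mu_n)$ if $L=\bigoplus O_Ex_i$ and
$L'=\bigoplus\varpi^{-\mu_i}O_Ex_i$. We denote by $\cH_n$ the space of finitely
supported $\QQ$-valued functions on the set of such $\mu$ with
$\mu_i=-\mu_{n+1-i}$, and put $f(L,L')=f(\inv(L,L'))$. This is the spherical
Hecke algebra of the unramified group $\U_n$.

\subsection{Orbital integrals and intersection numbers}\label{sec1oi}

As in \cite{Yun11} and \cite{Liu14}, we write orbital integrals as sums over
lattices. Let $V$ be a hermitian space of dimension $n$. A pair
$(g,y)\in\U(V)\times V$ is \emph{regular} if $y$ is a cyclic vector for $g$.
There is then a unique conjugate-linear involution $\tau$ of $V$ with $\tau y=y$
and $\tau g\tau=g^{-1}$, and it satisfies $(\tau a,\tau b)=(b,a)$. Put
$\ell(L)=[L:\bigoplus_{0\leq j<n}O_Eg^jy]$. For $f,\phi\in\cH_n$, the
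Fourier--Jacobi orbital integrals are
\begin{equation}\label{1fj}
 O(g,y;f)=\sum_{y\in L=L^\vee}f(L,gL),\qquad
 O'(g,y;\phi,s)=\sum_{L=\tau L,\ y\in L\cap L^\vee}\phi(L,gL)(-q^s)^{\ell(L)}.
\end{equation}
Suppose that $h(y)=1$. For a lattice $\Lambda\subset W=y^\perp$ put
$\hat\Lambda=\Lambda\oplus O_Ey$. The Bessel orbital integrals are defined on
$\cH_{n-1}\otimes\cH_n$ by
\begin{align*}
 O_B(g,y;f_1\otimes f_2)&=\sum_{\Lambda_1,\Lambda_2\subset W\text{ self-dual}}
   f_1(\Lambda_1,\Lambda_2)f_2(\hat\Lambda_2,g\hat\Lambda_1),\\
 O'_B(g,y;\phi_1\otimes\phi_2,s)&=\sum_{\Lambda\subset W}
   \phi_1(\Lambda,\tau\Lambda)\phi_2(\hat\Lambda,g\tau\hat\Lambda)(-q^s)^{\ell(\hat\Lambda)}.
\end{align*}
The primed sums belong to the general linear side and include the transfer
factor. We write $\partial$ for $d/ds$ at $s=0$. Base change defines a linear
automorphism $f\mapsto f'$ of $\cH_n$, recalled in Section \ref{sec2h}.

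Now let $V$ be non-split. Let $\cN=\cN(V)$ be the unitary Rapoport--Zink space of
signature $(1,n-1)$, $\cZ(y)\subset\cN$ the Kudla--Rapoport divisor, and
$\Gamma_g\subset\cN\times\cN$ the graph of $g$. If $h(y)=1$, then
$\cZ(y)=\cN(W)$, and $\Delta\subset\cN(W)\times\cN$ denotes the graph of the
inclusion. With the Hecke operators $\mathbb T_f$ of \cite{LRZ24}, put
\begin{align*}
 \Int_B(g,y;f)&=\chi\bigl(\mathbb T_f(\cO_\Delta)\Lt\cO_{(1,g)\Delta}\bigr),
   &&f\in\cH_{n-1}\otimes\cH_n,\\
 \Int(g,y;f)&=\chi\bigl(\mathbb T_{1\otimes f}(\cO_{\Gamma_1})\Lt\cO_{\Gamma_g}
   \Lt\cO_{\cZ(y)\times\cN}\bigr),&&f\in\cH_n.
\end{align*}
The operator $\mathbb T_f$ is a polynomial in atomic operators whose
commutativity is conjectured in \cite{LRZ24}. We do not use or prove that
conjecture. Proposition \ref{prop2int} shows that the two numbers are independent
of the order of the factors.

\subsection{The arithmetic fundamental lemmas}

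\begin{theo}[\textbf{The Bessel case}]\label{theo1b}
Let $V$ be non-split of dimension $n\geq2$, and $(g,y)$ regular with $h(y)=1$.
For every $f\in\cH_{n-1}\otimes\cH_n$,
\[\partial O'_B(g,y;f')=-\Int_B(g,y;f)\cdot\log q.\]
\end{theo}

\begin{theo}[\textbf{The Fourier--Jacobi case}]\label{theo1fj}
Let $V$ be non-split of dimension $n\geq1$, and $(g,y)$ regular. For every
$f\in\cH_n$,
\[\partial O'(g,y;f')=-\Int(g,y;f)\cdot\log q.\]
\end{theo}

\begin{rem}
Theorem \ref{theo1b} is the homogeneous, and strongest, form of the conjecture
of \cite{LRZ24}, where the case $n=2$ is proved. Theorem \ref{theo1fj} was
conjectured by E.~Chen \cite{Ch25}, who proved it for $n=2$. See \cite{Ho26} for
a related recent conjecture.

For the unit element, the AFL is due to W.~Zhang \cite{Zh21}, Mihatsch--Zhang
\cite{MZ24} and Z.~Zhang \cite{ZZ25}. Their proofs are global, and we do not use
their result. We do use Leslie's fundamental lemma for Hecke algebras
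\cite{Le23}, whose proof is global. For the unit element, Theorem \ref{theo1b}
is the case $h(y)=1$ of Theorem \ref{theo1fj}, and the fundamental lemma needed
there has a local proof by Beuzart-Plessis \cite{BP21}. In that case no global
argument remains.
\end{rem}

\subsection{Two symmetries}

We show that the difference of the two sides has two symmetries, and that no
nonzero function has both.

The first is invariance in $y$ under $\SL_2(O_F)$, acting by the Weil
representation. Neither side has it separately. On the analytic side, the defect
is the derivative of a gamma factor. On the geometric side, vertical curves have
no defect by Li--Zhang \cite{LZ22}, and we compute the defect of every CM point,
with arbitrary endomorphism order (Theorem \ref{theo3cm}). The closest earlier
formulae are those of Gross \cite{Gr86} for quasi-canonical liftings, of Howard
\cite{Ho12} for maximal orders, and of Q.~Li \cite{Li22} on Lubin--Tate spaces.

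The second is invariance under multiplication of $g$ by integral reflections
along $y$. The two symmetries force vanishing on the non-split space (Theorem
\ref{theo5van}). The uncertainty principle in this argument comes from
\cite{BP21} and \cite{LZ22}. The idea of combining a Fourier transform with rank
one perturbations appears in \cite{AGRS10}.

This accounts for one Hecke algebra. To reach the second one, we run the argument
on a boundary degeneration of $\U_{n+2r}$, in the spirit of \cite{SV17}, and then
let the extra coordinates tend to zero.

\medskip
The paper is arranged as follows.

Chapter \ref{sec2} collects the known results that we use, and shows that the
intersection numbers only depend on the generic fibres of the Hecke
correspondences. Chapter \ref{sec3} treats CM points.

Chapter \ref{sec4} introduces the degenerate orbital integrals and proves their
symmetries and their fundamental lemma. Chapter \ref{sec5} proves their
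arithmetic fundamental lemma, which contains Theorem \ref{theo1fj}. Theorem
\ref{theo1b} is deduced in Chapter \ref{sec6}.

An appendix contains the intersection theory that we need on formal schemes.

\section{Hecke algebras and Hecke correspondences}\label{sec2}

\subsection{Base change}\label{sec2h}

The $\GL_n(F)$-orbit of a lattice $\Lambda=xO_E^n\subset E^n$ is determined by
$\inv(\Lambda,\bar\Lambda)$. For a spherical Hecke function $\varphi$ on
$\GL_n(E)$, define $\varphi^S\in\cH_n$ by
\[\varphi^S(\Lambda,\bar\Lambda)=\int_{\GL_n(F)}\varphi(x^{-1}u)(-1)^{(n-1)v(\det x^{-1}u)}du.\]
The maps $\varphi\mapsto\varphi^S$ and $\varphi\mapsto\mathrm{BC}(\varphi)$ are
onto $\cH_n$ and have the same kernel (\cite{Of04}, \cite{Le23},
\cite[\S3]{LRZ24}). If $f=\mathrm{BC}(\varphi)$, we put $f'=\varphi^S$.

Let $\gamma$ match $(1,g)$. In the integral $\mathrm{Orb}(\gamma,\varphi,s)$ of
\cite[\S3.2]{LRZ24}, integrate over $h_2$ and put $\Lambda=h_1O_E^{n-1}$. This
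gives $\omega(\gamma)\mathrm{Orb}(\gamma,\varphi,s)=q^{cs}O'_B(g,y;f',2s)$ for an
integer $c$. So Theorem \ref{theo1b} is the identity
$2\langle g\Delta,\mathbb T_f\Delta\rangle\log q=-\omega(\gamma)\partial\mathrm{Orb}(\gamma,\varphi)$
conjectured there. We use three facts.
\begin{itemize}
\item[(H1)] $O'_B(g,y;f',0)=O_B(g,y;f)$ for all $f\in\cH_{n-1}\otimes\cH_n$, on
both hermitian spaces \cite{Le23}. The right side is zero if $V$ is non-split.
\item[(H2)] A function $f\in\cH_{n-1}\otimes\cH_n$ is determined by its regular
orbital integrals $O_B(\,\cdot\,;f)$ \cite[\S8]{LRZ24}.
\item[(H3)] If $f$ is supported on $\{\mu'\leq\mu\}$ for the dominance order, so is $f'$.
\end{itemize}
To see (H3), let $\varphi$ be the characteristic function of the double coset of
type $(\mu_1,\dots,\mu_{\lfloor n/2\rfloor},0,\dots,0)$. Then $\varphi^S$ is
supported below $\mu$ by the triangle inequality for $\inv$. The Satake
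transform of $\mathrm{BC}(\varphi)$ has leading exponent $\mu$, so these
functions $\mathrm{BC}(\varphi)$ form a triangular basis of $\cH_n$.

\subsection{The Weil representation and special divisors}

Fix an unramified additive character $\psi$ of $F$. Let $n(b)$ and $n^-(b)$ be
the upper and lower unipotent matrices of $\SL_2(F)$, and $w$ the Weyl element.
The Weil representation on functions and distributions on $V$ is given by
\[\omega(n(b))\Phi(x)=\psi(bh(x))\Phi(x),\quad
 \omega(\mathrm{diag}(a,a^{-1}))\Phi(x)=\eta(a)^n|a|^n\Phi(ax),\quad
 \omega(w)\Phi=\pm\widehat\Phi,\]
with the minus sign for $V$ non-split. Measures are self-dual. We call $\Phi$
\emph{spherical} if it is fixed by $\SL_2(O_F)$. Equivalently, it is fixed by $w$
and supported on $\{h(x)\in O_F\}$.

\begin{lem}\label{lem2unc}
Let $V=V'\perp V''$ with $V'\neq0$. A locally integrable spherical function
supported on $\{h(x')\in\varpi O_F\}$ vanishes almost everywhere.
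\end{lem}
\begin{proof}
It is fixed by $n(\varpi^{-1}O_F)$ acting in the variable $x'$ alone. Conjugating
by $\omega(w)$, we get the same for $n^-(\varpi^{-1}O_F)$. These groups generate
$\SL_2(F)$, so the function is supported on $\{h(x')=0\}$.
\end{proof}

The space $\cN$ parametrizes framed, principally polarized strict formal
$O_F$-modules $X$ with an $O_E$-action of signature $(1,n-1)$. Let $\cE$ be the
canonical lifting of signature $(0,1)$. Then $V$ is the space of $O_E$-linear
quasi-homomorphisms $\cE\to X$ over $\FF$, and $\cZ(x)$ is the locus where $x$
lifts to a homomorphism. See \cite{ACZ16,Mi22} for the foundations when
$F\neq\QQ_p$. We use the following facts.
\begin{itemize}
\item[(G1)] (\cite{Vo10,VW11,KR11}, \cite[\S2]{LZ22}.) The space $\cN$ is formally
smooth over $\breve O$ of relative dimension $n-1$, and $\cN_{\rm red}$ has
dimension $\lfloor(n-1)/2\rfloor$. For $x\neq0$, $\cZ(x)$ is a Cartier divisor,
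flat if $n\geq2$, and empty unless $h(x)\in O_F$. The intersection of the
$\cZ(x_i)$ over a basis of $V$ is a proper scheme. For $z\in\cN(\FF)$, the lattice
$B=\{x:z\in\cZ(x)\}$ is a vertex lattice: $\varpi B^\vee\subset B\subset B^\vee$.
The Dieudonn\'e lattice $M\subset V\otimes_E\breve E$ of $z$ satisfies
$[M+\mathrm{Fr}M:M]=1$, $B\otimes\breve O=\bigcap\mathrm{Fr}^iM$ and
$B^\vee\otimes\breve O=\sum\mathrm{Fr}^iM$.
\item[(G2)] (\cite{RZ96,CF00,Ki06}.) The period map from the generic fibre of
$\cN$ to $\mathbb P^{n-1}$ is \'etale and $\U(V)$-equivariant. Its image on
classical points is the weakly admissible locus. A classical point $z$ has a
self-dual \emph{Tate lattice} $\Lambda_z=\mathrm{Hom}_{O_E}(T\cE,TX)$, and the points
with the same period correspond to the self-dual lattices in the split space
$V^+=\Lambda_z\otimes\QQ$. A vector $x\in V$ lifts to a quasi-homomorphism exactly
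over a hyperplane of periods. There $x\in V^+$, and $z\in\cZ(x)$ if and only if
$x\in\Lambda_z$. The generic fibre of $\cZ(x)$ is open and closed in the inverse
image of this hyperplane.
\item[(G3)] (\cite[Theorem 5.3.2 and Lemma 6.3.1]{LZ22}.) For a complete curve
$\mathcal C\subset\cN_{\rm red}$, the function
$x\mapsto\deg\cO(\cZ(x))|_{\mathcal C}$ extends to a spherical Schwartz function on $V$.
\end{itemize}

\subsection{Spaces of isogenies}

For $d\geq0$, let $\cI=\cI_d\subset\cN\times\cN$ be the locus where $\varpi^d$
times the quasi-isogeny $X\to X'$ given by the framings lifts to a homomorphism.
It is projective over each factor, and \'etale over it on generic fibres. We take
$d$ as large as needed. Dimension means the Krull dimension of affine rings. The
next lemma is a local version of the dimension count of B\"ultel--Wedhorn \cite{BW06}.

\begin{lem}\label{lem2dim}
The special fibre of $\cI$ has dimension at most $n-1$. Let $x\neq0$. If $n$ is
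even or $h(x)$ is a unit, the special fibre of $\cI\cap(\cZ(x)\times\cN)$ has
dimension at most $n-2$.
\end{lem}
\begin{proof}
Let $\mathrm{Spf}\,R$ be an affine open subset and $\mathfrak p\ni\varpi$ a prime of $R$.
The groups $X,X'$ algebraize over $R$.

Suppose that they are supersingular at $\mathfrak p$. Along any continuous map
$R/\mathfrak p\to\FF[[t]]$ they are isogenous to constant groups \cite{Ka79,OZ02}. So
the framings extend over $\mathrm{Spec}\,\FF[[t]]$, and the map factors through
$\cN_{\rm red}^2$. Hence $\mathfrak p$ is open, and
$\dim R/\mathfrak p\leq2\lfloor(n-1)/2\rfloor$. If $h(x)$ is a unit, the bound on
$\cZ(x)\times\cN$ improves to $\lfloor(n-2)/2\rfloor+\lfloor(n-1)/2\rfloor=n-2$.

Otherwise the first projection has a finite fibre at $\mathfrak p$, because the
non-basic affine Deligne--Lusztig varieties of signature $(1,n-1)$ have dimension
zero \cite{GHN19}. Then $\dim R/\mathfrak p$ is at most the dimension of the special
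fibre of $\cN$, respectively of $\cZ(x)$.
\end{proof}

Let $c(\Lambda,\Lambda')$ be an isometry-invariant function of the two Tate
lattices. It is locally constant on the generic fibre of $\cI$. We write
$\hor c$ for the combination of the structure sheaves of the flat closures of its
level sets, with the values of $c$ as coefficients. We use the same notation on
$\cI\cap(\cZ(x)\times\cN)$, where $c$ may also depend on $x\in V^+$, and on
spaces of triples of isogenous groups.

\begin{prop}\label{prop2int}
(1) In the definition of $\Int(g,y;f)$, one may replace
$\mathbb T_{1\otimes f}(\cO_{\Gamma_1})$ by $\hor f$.

(2) We have $\Int_B(g,y;f_1\otimes f_2)=\chi(\hor c\Lt\cO_{\Gamma_g})$, where $\hor c$
is formed on $\cZ(y)\times\cN$ and
\[c(\hat\Lambda_1,\Lambda')=\sum_{\Lambda_2}f_1(\Lambda_1,\Lambda_2)f_2(\hat\Lambda_2,\Lambda').\]

(3) Let $\cK_1,\cK_2$ be any classes on the isogeny spaces of $W,V$ with generic
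multiplicities $f_1,f_2$, and $i:\cN(W)\to\cN$ the inclusion. Then
$\Int_B(g,y;f_1\otimes f_2)=\chi(\cK_1\Lt(i\times gi)^*\cK_2)$.
\end{prop}
\begin{proof}
On $\cI\cap\Gamma_g\cap(\cZ(y)\times\cN)$ the vectors $(\varpi^dg)^jy$ lift, so
this is a proper scheme. The operators $\mathbb T_f$ are built from pull-backs
and push-forwards along correspondences of bounded isogenies, and they are the
usual Hecke operators on generic fibres. Thus
$\mathbb T_{1\otimes f}(\cO_{\Gamma_1})$ is supported on $\cI$, and
$\mathbb T_{f_1\otimes f_2}(\cO_\Delta)$ on $\cI\cap(\cZ(y)\times\cN)$, with generic
multiplicities $f$ and $c$. By Lemma \ref{lem2dim}, these multiplicities determine
their cycles in dimension $n$ and $n-1$. Now (1) and (2) follow from Lemma
\ref{lemA}. The same applies to the composite of $\cK_1$ with $(i\times1)^*\cK_2$,
which gives (3) by the projection formula.
\end{proof}

Let $g\in\U(V)$ have separable characteristic polynomial, and let
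$K=\prod K_i\subset E[g]$ be the algebra of self-adjoint elements. We call $i$
\emph{inert} if $K_i\otimes E$ is a field.

\begin{lem}\label{lem2fix}
The special fibre of $\cI\cap\Gamma_g$ is a scheme, and it is quasi-compact
modulo the centralizer of $g$. On generic fibres the intersection is transversal.
The weakly admissible periods fixed by $g$ are indexed by the pairs $(i,\sigma)$
with $i$ inert and $\sigma:K_i\otimes E\to C$ an $E$-embedding.
\end{lem}
\begin{proof}
Over a domain $R/\mathfrak p$ in the special fibre, $E[g]$ acts on $X$ up to isogeny.
Each factor has complex multiplication by a field, so it is isoclinic at every
point, and its slope is constant. Hence $X$ is supersingular, and $\mathfrak p$ is open as
in Lemma \ref{lem2dim}. At an $\FF$-point we have $\varpi^dgB\subset B$. There are
finitely many such vertex lattices modulo the centralizer, so (G1) gives the
quasi-compactness.

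In period coordinates, $\cI$ is the diagonal of $\mathbb P^{n-1}\times\mathbb P^{n-1}$.
It meets the graph of $g$ transversally, at the eigenlines. For such a period, the
filtered isocrystal decomposes along the factors of $E[g]$ into pieces of rank
one. It is weakly admissible exactly when each piece has degree zero. This means
that the factor containing the eigenline is stable under the adjoint involution.
\end{proof}

\section{CM points and special divisors}\label{sec3}

\subsection{The formula}

Let $K/F$ be a finite extension such that $K_E=K\otimes E$ is a field. Denote by
$\pi,e,q_K,\ord$ its uniformizer, ramification index, residue cardinality and
normalized valuation, and by $\mathfrak d$ a generator of its different. A
\emph{hermitian $K_E$-line} is a line over $K_E$ with an $E$-valued hermitian form
for which the adjoint of $c\in K_E$ is $\bar c$. It carries a $K$-valued quadratic
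form $Q$, defined by $(cx,x)=\mathrm{Tr}_{K_E/E}(cQ(x)/\mathfrak d)$.

Let $V=V_1\perp V_2$ be non-split, with $V_1$ a hermitian $K_E$-line. Fix the
period given by an embedding $\sigma:K_E\to C$. The groups with this period are
isogenous to $X_1\times\cE^{\dim V_2}$, where $X_1$ has complex multiplication by
$K_E$. Thus $V^+=V_1^+\perp V_2$, and $V_1^+$ is the other hermitian $K_E$-line
because $V^+$ is split. For a self-dual lattice $\Lambda\subset V^+$, let
$z_\Lambda$ be the corresponding point. For $x=(x_1,x_2)\in V$ with $x_1\neq0$, let
$I_\Lambda(x)\in\QQ$ be the valuation at $z_\Lambda$ of a local equation of $\cZ(x)$.

The form $Q(x_1)-Q(u)$ on $V_1^+\oplus V_1$ is anisotropic of dimension four over
$K$. Let $D_j$ be the lattice on which it has order at least $j$. Put
\[\theta_0=\frac{q_K}{q_K+1},\qquad\bk=\theta_0\sum_{j\geq0}q_K^j\CF_{D_j},\qquad
 \langle\Phi,\bk\rangle(x)=\int_{V_1^+}\Phi(u,x_2)\bk(u,x_1)\,du,\]
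and $J_\Lambda=e^{-1}\langle\CF_\Lambda,\bk\rangle$. The contraction
$\langle\ ,\ \rangle$ is equivariant for the Weil representations of $\SL_2(F)$.

\begin{theo}\label{theo3cm}
The difference $\epsilon_\Lambda=I_\Lambda-J_\Lambda$ is a spherical Schwartz
function on $V$. Consequently
\begin{equation}\label{3defect}
 (1-\omega(w))I_\Lambda(x)=\frac1{e(1-q_K^{-2})}\int_{V_1^+}
 \frac{\CF_\Lambda(u,x_2)}{|Q(x_1)-Q(u)|_K}\,du .
\end{equation}
\end{theo}

The kernel $\bk$ has a description on the tree of $\SL_2(K)$. Let $o_j$ be the
vertices of the standard apartment, with $o_0$ fixed by $\SL_2(O_K)$ and $o_j$
tending to the end $\infty$ fixed by the upper Borel subgroup. Since
$\omega(w)\CF_{D_0}=-q_K^{-1}\CF_{D_{-1}}$, the function $\CF_{D_0}$ is fixed by the
stabilizer of the edge $o_0\to o_1$. Attach $\theta_0\,\omega(\gamma)\CF_{D_0}$ to the
edge $\gamma(o_0\to o_1)$, and its negative to the reversed edge. The edge
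$o_j\to o_{j+1}$ receives $\theta_0q_K^j\CF_{D_j}$. So $\bk$ is the sum along the
ray from $o_0$ to $\infty$, and
\[\bk-\omega(w)\bk=\theta_0\sum_{j\in\ZZ}q_K^j\CF_{D_j}=(1-q_K^{-2})^{-1}|Q(x_1)-Q(u)|_K^{-1}.\]
Hence \eqref{3defect} follows from the first assertion of the theorem.

\subsection{A Hecke relation}

Assume $n\geq2$. Put $a=\mathrm{diag}(\varpi,\varpi^{-1})$. We let $b$ run through
\[n(\beta)a\quad(\beta\in O_F/\varpi^2),\qquad n(\beta/\varpi)\quad(\beta\in(O_F/\varpi)^\times),\qquad a^{-1},\]
which represent the cosets in $\SL_2(O_F)a\,\SL_2(O_F)$. Write $\Lambda'\sim\Lambda$ if
both lattices are self-dual and $[\Lambda:\Lambda\cap\Lambda']=1$. There is a constant $c$
such that the operator $\bT=(-q)^{n-2}\sum_b\omega(b)+c$ satisfies
\begin{equation}\label{3hecke}
 \sum_{\Lambda'\sim\Lambda}\CF_{\Lambda'}=\bT\CF_\Lambda\quad\text{on }V^+.
\end{equation}
Indeed, outside $\Lambda$ both sides are the characteristic function of
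$\{u\in\varpi^{-1}\Lambda:h(u)\in O_F\}$. For $u\in\Lambda$, the left side is $q$
times the number of isotropic lines in $\Lambda/\varpi\Lambda$ orthogonal to $u$. Both
sides increase by $q(-q)^{n-2}$ from anisotropic to nonzero isotropic residue
classes, and by $q^{2n-2}$ from there to the zero class.

For a family of functions $(\Phi_\Lambda)$ on $V$, put
$\cD\Phi_\Lambda=\sum_{\Lambda'\sim\Lambda}\Phi_{\Lambda'}-\bT\Phi_\Lambda$.

\begin{lem}\label{lem3hecke}
The functions $\cD I_\Lambda$ and $\cD J_\Lambda$ are spherical Schwartz functions.
\end{lem}
\begin{proof}
By \eqref{3hecke}, $\cD J_\Lambda$ is a multiple of
$\sum_b\langle\omega(b)\CF_\Lambda,\bk-\omega(b)\bk\rangle$. As $b$ fixes $\infty$,
the function $\bk-\omega(b)\bk$ is the finite sum along the path from $o_0$ to
$bo_0$. So the terms are Schwartz functions, and $\SL_2(O_F)$ permutes them.

For $I_\Lambda$, extend scalars so that $z=z_\Lambda$ is a section of $\cN$. Let
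$\cK=\hor{\CF_{\Lambda'\sim\Lambda}}$ on $\cI_1$. We compute
$\chi(\cK\Lt\cO_{z\times\cN}\Lt\cO_{\cN\times\cZ(x)})$, divided by the degree of
the extension, in two ways. By Lemma \ref{lemA}, $\cK\Lt\cO_{z\times\cN}$ is the sum
of the points $z_{\Lambda'}$, a combination of complete vertical curves, and
closed points. By (G3) we obtain $\sum I_{\Lambda'}(x)$ plus a spherical Schwartz function.

On the other hand, the push-forward of $\cK\Lt\cO_{\cN\times\cZ(x)}$ to the first
factor is supported on the flat divisor $\cZ(\varpi x)$. So its cycle can be read on
the generic fibre. Write $\bT\Phi(x)=\sum_{|j|\leq1}c_j\Phi(\varpi^jx)$. The $c_j$
depend only on $h(x)$, and are the same for $V$ and $V^+$. By \eqref{3hecke} and
(G2), the cycle is $\sum c_j\cZ(\varpi^jx)$. By Lemma \ref{lemA}, its intersection
with $z$ is $\bT I_\Lambda(x)$.
\end{proof}

\subsection{The formal group of extensions}

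Let $X$ be the group of $z_\Lambda$, defined over the ring of integers $O'$ of a
finite extension of $\breve E$, and let $B\subset V$ be the vertex lattice of its
reduction. Let $\mathfrak l\subset\mathrm{Lie}X\otimes C$ be the rank one part in the
signature $(1,n-1)$. It is an isogeny invariant, and we fix a coordinate on it.

For an Artin local $O'$-algebra $R$, let $\cA(R)$ be the set of extensions
$0\to X\to Y\to\cE\to0$ over $R$ of strict $O_F$-modules with $O_E$-action, together
with a splitting over $\FF$. This is a closed subfunctor of the deformation functor
of $(X\times\cE)_\FF$, and an $O_E$-module under Baer sum. By Grothendieck--Messing
theory, the liftings along a square-zero ideal $\mathfrak a$ form a torsor under
$\mathrm{Hom}_{O_E}(\mathrm{Fil}\,\mathbb D(\cE),\mathrm{Lie}X)\otimes\mathfrak a$, and the
first factor has rank one. So $\cA$ is a one-dimensional formal group over $O'$.

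An element $x\in B$ changes the splitting of the trivial extension. This gives
$s_x\in\cA(O')$, which vanishes modulo an ideal exactly when $x$ lifts modulo that
ideal. Hence
\begin{equation}\label{3val}
 I_\Lambda(x)=v(s_x)\quad(x\in B),\qquad I_\Lambda(x)=0\quad(x\notin B).
\end{equation}
Recall that the universal cover $\tilde X=\varprojlim_{\varpi}X$ is unchanged by
reduction modulo an ideal of definition \cite[\S3.1]{SW13}. Fix a generator
$\bt$ of $T\cE\subset\tilde\cE(O_C)$. Every $x\in V$ and every $u\in V^+$ then gives an
element $x(\bt)$, respectively $u(\bt)$, of $\tilde X(O_C)$. Let $[x]\in X(O_C)$ be the
image of $x(\bt)$.

\begin{lem}\label{lem3kappa}
There is a homomorphism $\kappa:\cA\to X$ over $O_C$, injective on $O_C$-points,
with $\kappa(s_x)=[x]$ for $x\in B$. If $x\in V$ and $[x]\in\kappa(\cA(O_C))$, then
$x\in B$. The map $\log_X\circ\kappa$ takes values in $\mathfrak l$ and is a nonzero
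multiple of $\log_\cA$.
\end{lem}
\begin{proof}
Let $Y$ be the universal extension over $O_C[[t]]$ and $\varsigma$ its splitting
over $\FF$. The image in $Y$ of $\varsigma(\bt)\in\tilde Y(O_C[[t]])$ maps to zero in
$\cE$, so it is a point $\kappa$ of $X$. This is an $O_E$-linear homomorphism
$\cA\to X$, and $\kappa(s_x)=[x]$.

Suppose that $\kappa(\alpha)=[x]$. Then the quasi-section $\varsigma-x$ of $Y_\alpha$
sends $T\cE$ into $TY_\alpha$. Over $C$, the Hodge filtration is spanned by the image
of the Tate module under the quasi-logarithm \cite[\S3.2]{SW13}. So $\varsigma-x$
respects Hodge filtrations, and lifts to a quasi-homomorphism over $O_C$. It is
integral on Tate modules, hence a section. Therefore $x\in B$, and $\alpha=s_x$ if
$\alpha$ is algebraic over $O'$.

In particular $\kappa$ is injective on algebraic points. The homomorphism
$\log_X\circ\kappa$ is thus a nonzero multiple of $\log_\cA$, with values in
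$\mathfrak l$ by $O_E$-linearity. So the kernel of $\kappa$ consists of torsion points.
These are algebraic, and the kernel is trivial.
\end{proof}

For $\rho\in\QQ$, let $\mathbb D_\rho\subset\mathfrak l$ be the disc $v\geq\rho$. Every
lattice $\Lambda'\subset V^+$, self-dual or not, gives a group $X_{\Lambda'}$ isogenous
to $X$. Let $G_\rho(\Lambda')$ be the identity component of the rigid analytic group
$\log^{-1}(\mathbb D_\rho)\subset X_{\Lambda'}^{\rm rig}$ over $C$.

For $r>0$, the map $\log_X\circ\kappa$ is a finite \'etale covering from the disc
$\cA_r=\{v\geq r\}$ onto a disc $\mathbb D_{\rho(r)}$. So $\kappa(\cA_r)$ is open and closed
in $\log^{-1}(\mathbb D_{\rho(r)})$, and equals $G_{\rho(r)}(\Lambda)$. By the theory of
Newton polygons, $\rho(r)$ is piecewise linear, with slope the number of zeros of
$\log_\cA$ in $\cA_r$. These zeros are the torsion points. Put
$\rho_\Lambda=\lim_{r\to0}\rho(r)$. Then \eqref{3val} and Lemma \ref{lem3kappa} give
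\begin{equation}\label{3int}
 I_\Lambda(x)=\int_{\rho_\Lambda}^\infty
 \frac{\CF_{G_\rho(\Lambda)}([x])}{|G_\rho(\Lambda)_{\rm tors}|}\,d\rho .
\end{equation}

Consider the pairs $(u,x)\in V^+\oplus V$ such that $x(\bt)-u(\bt)$ maps into
$G_\rho(\Lambda')$ for all $\Lambda'$. For product lattices, $G_\rho(\Lambda')$ lies in the
factor $X_1$. So these are the pairs with $u_2=x_2$ and $(u_1,x_1)\in\fB_\rho$, for a
subgroup $\fB_\rho\subset V_1^+\oplus V_1$ which depends only on $X_1$ up to isogeny.
Isogenies are finite \'etale on generic fibres, and therefore map identity components
onto identity components. An inverse limit of nonempty finite sets is nonempty, so
\begin{equation}\label{3ball}
\begin{gathered}
 {[x]}\in G_\rho(\Lambda)\iff(u_1,x_1)\in\fB_\rho\text{ for some }u_1\text{ with }(u_1,x_2)\in\Lambda,\\
 G_\rho(\Lambda)_{\rm tors}=\fB_\rho^+/(\fB^+_\rho\cap\Lambda),\qquad\text{where }\fB_\rho^+=\fB_\rho\cap V_1^+ .
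\end{gathered}
\end{equation}

\subsection{Proof of the formula}

Multiplying the polarization of $X_1$ by $\pi$ multiplies $Q$ by $\pi$ on both
$V_1$ and $V_1^+$, and does not change $\fB_\rho$. While we determine $\fB_\rho$, we may
therefore assume that $Q$ takes unit values on $V_1^+$. Write
$D_0=\Lambda_1\oplus B_1$. Then $\Lambda_1$ is self-dual and $B_1^\vee=\pi^{-1}B_1$.
We take for $X_1$ the point of $\cN(V_1)$ with Tate lattice $\Lambda_1$. It is the only
point with its period on which $O_{K_E}$ acts. Hence it is defined over
$\breve K=\sigma(K_E)\breve E$.

\begin{lem}\label{lem3ball}
For a suitable coordinate on $\mathfrak l$, there is $\theta\in[-\infty,\infty)$ such that,
for $\rho$ outside a discrete set,
\[\fB_\rho=\pi^{\lceil e\rho-\theta\rceil}\Lambda_1\oplus\pi^{\lceil e\rho-1\rceil}B_1.\]
\end{lem}
\begin{proof}
For $c\in K_E^\times$ we have $c\fB_\rho=\fB_{\rho+v(c)}$. In particular $\fB_\rho$ is an
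$O_{K_E}$-module. The absolute Galois group of $\breve K$ acts on $V_1^+$ by a crystalline
character $\chi$ with Hodge--Tate weights $\pm1$ at $\sigma,\bar\sigma$, and $0$ elsewhere.
Such a character is determined by its weights. So $\chi^{\pm1}$ is the quotient of the
Lubin--Tate character of $K_E$ by its conjugate, and $\chi$ takes the value $-1$. The
Galois action preserves $G_\rho(\Lambda')$ for $\Lambda'=\pi^j\Lambda_1$, and sends
$x(\bt)-u(\bt)$ to a unit multiple of $x(\bt)-\chi u(\bt)$. Hence $\fB_\rho$ is stable under
$(u,x)\mapsto(-u,x)$, and $\fB_\rho=\fB^+_\rho\oplus\fB^-_\rho$ with $\fB^-_\rho\subset V_1$.

The map $x\mapsto\log[x]$ from $V_1$ to $\mathfrak l$ is $\sigma$-linear. It is injective,
since no nonzero $x$ lifts to $X_1$. If $x\in\fB_\rho^-$, then $v(\log[x])\geq\rho$. For
small $x$ the converse holds by \eqref{3ball}, because $s_x$ lies in a disc on which
$\log_\cA$ is an isometry. By homogeneity it holds for all $x$. We normalize the coordinate
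so that $v(\log[x])=1/e$ for a generator $x$ of $B_1$. Finally
$\fB_\rho^+\neq V_1^+$, since $\cA_r$ has finite torsion. So $\fB_\rho^+$ is either always
zero, which is the case $\theta=-\infty$, or a decreasing family of ideals with
$\pi\fB_\rho^+=\fB^+_{\rho+1/e}$.
\end{proof}

For any $V=V_1\perp V_2$ and any $\Lambda$, formulae \eqref{3int} and \eqref{3ball} now give
\begin{equation}\label{3avg}
 I_\Lambda(x)=\int_{\rho_\Lambda}^\infty\CF_{\fB^-_\rho}(x_1)
 \avg_{u\in\fB_\rho^+}\CF_\Lambda(u,x_2)\,d\rho .
\end{equation}
It follows that $B=(B\cap V_1)\perp(B\cap V_2)$, and that
$B\cap V_1=\{x_1:v(\log[x_1])>\rho_\Lambda\}$. This is an $O_{K_E}$-stable vertex lattice in
$V_1$, and there are finitely many of those. Hence
\begin{equation}\label{3bound}
 \rho_\Lambda\text{ is bounded independently of }\Lambda.
\end{equation}
Under our normalization of $Q$, the function $J_\Lambda$ is the right side of \eqref{3avg}
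with $\theta_0$ and $0$ in place of $\theta$ and $\rho_\Lambda$.

\begin{lem}\label{lem3theta}
We have $I_{\Lambda_1}=J_{\Lambda_1}$ on $V_1$, and $\theta=\theta_0$.
\end{lem}
\begin{proof}
The Dieudonn\'e lattice of $X_1$ is a fractional ideal $(\pi^{a_i})_i$ of
$O_{K_E}\otimes_{O_E}\breve O$, whose factors are permuted cyclically by $\mathrm{Fr}$. By (G1),
$\sum_i\max(a_i-a_{i+1},0)=1$, so $\max a_i-\min a_i=1$ and $B^\vee=\pi^{-1}B$. Thus $B=B_1$.
By \eqref{3avg}, $I_{\Lambda_1}(x)-I_{\Lambda_1}(x/\pi)$ lies in $(0,1/e]$ for $0\neq x\in B_1$.
It lies in $e^{-1}\ZZ$ since $X_1$ is defined over $\breve K$. So it equals $1/e$, which
is also the value for $J_{\Lambda_1}$. This proves the first assertion.

Now let $V_2$ be a hyperbolic plane and $\Lambda=\Lambda_1\oplus O_E^2$. Then
$\epsilon_\Lambda=0$. Sum $\epsilon_{\Lambda^{(k)}}$ over all walks
$\Lambda\sim\Lambda^{(1)}\sim\dots\sim\Lambda^{(k)}$. Since $\bT$ preserves spherical
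functions, Lemma \ref{lem3hecke} shows that the sum is a spherical Schwartz function. It is
supported on $\{x_1\in B_1\}$, because $B_1$ is the largest integral $O_{K_E}$-lattice in
$V_1$. Being fixed by $w$, it is invariant under translation by $B_1^\vee\supsetneq B_1$. So it is zero.

For $u\in V_1^+$, let $\Phi(u)$ be the number of walks with $u\in\Lambda^{(k)}$. Then
$\Phi(u)\leq\Phi(0)$, with equality if and only if $u\in\varpi^k\Lambda_1$. Let $\Psi$ be the
piecewise linear interpolation of $j\mapsto\avg_{\pi^j\Lambda_1}\Phi$. Then
$\Psi(t)=\Phi(0)$ exactly for $t\geq ek$, and $\Psi$ is strictly increasing on $[ek-1,ek]$.
Evaluate the vanishing sum at $(x_1,0)$ and $(x_1/\pi,0)$, and subtract. By \eqref{3avg} and
\eqref{3bound},
\[\Psi(j-\theta)=\Psi(j-\theta_0)\qquad\text{for all integers }j\geq j_0,\]
with $j_0$ independent of $k$. Take $k$ large. The cases $j=ek$ and $j=ek+1$ show that
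$ek-\theta\in[ek-1,ek)$. The case $j=ek$ then gives $\theta=\theta_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo3cm}]
The case $n=1$ is in Lemma \ref{lem3theta}. Let $n\geq2$, and return to the original
form $Q$. Replacing $Q$ by $\pi Q$ changes $\bk\,du$ by a multiple of $\CF_{D_{-1}}du$. So
by \eqref{3avg}, \eqref{3bound} and Lemma \ref{lem3theta}, $\epsilon_\Lambda$ is a combination of
the Schwartz functions $\langle\CF_\Lambda,\CF_{D_j}\rangle$, with $j$ in a finite set independent
of $\Lambda$. It is supported on $\{h(x)\in O_F\}$, as $I_\Lambda$ and $J_\Lambda$ are.
Hence there is an even $k\geq0$ such that all $\epsilon_\Lambda$ are fixed by
$\Gamma_0(\varpi^k)\subset\SL_2(O_F)$. Take $k$ minimal, and suppose that $k\geq2$.

In the tree of $\SL_2(F)$, the group $\Gamma_0(\varpi^k)$ is the pointwise stabilizer of the
segment $\Sigma$ of length $k$ from $o_0$ toward $\infty$. The segments $b\Sigma$ with
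$b\neq a^{-1}$ start at the vertices outside $\Sigma$ at distance two from $o_0$, and then run
into $\Sigma$ and end in it. So $\Gamma_0(\varpi^k)$ permutes them, and fixes
$\sum_{b\neq a^{-1}}\omega(b)\epsilon_\Lambda$. By Lemma \ref{lem3hecke}, it also fixes
$\omega(a^{-1})\epsilon_\Lambda$. Thus every $\epsilon_\Lambda$ is fixed by
$n^-(\varpi^{k-2}O_F)$, which contradicts the minimality of $k$.
\end{proof}

\section{Degenerate orbital integrals}\label{sec4}

\subsection{Definitions}

In this chapter, $V$ is either hermitian space of dimension $n\geq1$. Fix $r\geq0$, and let
$\bV=Y_1\oplus Y_2\oplus Y_3$, where $Y_2=V$, and $Y_1,Y_3$ are dual isotropic spaces of
dimension $r$ orthogonal to $V$. Put $N=n+2r$. We consider elements
$m=(m_1,m_2,m_3)=(\lambda,g,\lambda^{*-1})$ of the Levi subgroup $\GL(Y_1)\times\U(V)$. A regular
pair $(m,y)$ is \emph{strongly regular} if $m$ has separable characteristic polynomial on $\bV$. Put
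\[P_m(t)=\det(\lambda)\det(t-g),\]
and let $\|P_m\|$ be the maximum of the absolute values of its coefficients.

For a lattice $L\subset\bV$, let $\gr^+L=\bigoplus\gr_i^+L$ be the graded lattice for the flag
$Y_1\subset Y_1\oplus Y_2$, and $\gr^-L$ the one for $Y_3\subset Y_3\oplus Y_2$. Thus
$\gr_1^+L=L\cap Y_1$ and $\gr_1^-L=\pr_1L$. Let $\mu_m(L)\in\ZZ^N$ be the concatenation of the
three vectors $\inv(\gr_i^+L,m_i\gr_i^-L)$. We call $\mu\in\ZZ^N$ \emph{$c$-bounded} if its partial
sums $S_0,\dots,S_N$ are at most $c$. A \emph{weight} is a function on $\ZZ^N$ supported on
$c$-bounded vectors for some $c$. We view $f\in\cH_n$ as a weight supported on the vectors
$(0^r,\mu,0^r)$. Put
\[\ell_i(L)=\Bigl[\gr_i^+L:\bigoplus_{0\leq j<\dim Y_i}O_Em_i^jy_i\Bigr],\qquad
 \ell=\ell_1+\ell_2+\ell_3+(n+r)v(\det\lambda).\]
For $(m,y)$ strongly regular, $f\in\cH_n$ and a weight $\phi$, define
\[O(m,y;f)=\sum_{y\in L=L^\vee}f(\mu_m(L)),\qquad
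 O'(m,y;\phi,s)=\sum_{L=\tau L,\ y\in L\cap L^\vee}\phi(\mu_m(L))(-1)^{\ell(L)}q^{s\ell_2(L)}.\]
Here $\tau$ is attached to $(m,y)$. It preserves $Y_2$ and exchanges $Y_1$ with $Y_3$. For $r=0$
we recover \eqref{1fj}.

Only finitely many $L$ have $y\in L\cap L^\vee$ and operator norm $\|m\|_L$ below a given bound.
So the sums are finite by the next lemma. Let $a_k$ act on $Y_1,Y_2,Y_3$ by
$\varpi^{-k},1,\varpi^k$, and put $\varepsilon=(1^r,0^n,(-1)^r)$.

\begin{lem}\label{lem4bound}
(1) If $\mu_m(L)$ is $c$-bounded, then $\|m\|_L$ is bounded in terms of $c$ and $m$, and
$\|P_m\|\leq q^c$.

(2) If $k$ is large and $\inv(L,ma_kL)-k\varepsilon$ is $c$-bounded, then $\|m\|_L$ is bounded in
terms of $c$ and $m$.

(3) For fixed $L$ and large $k$, we have $\inv(L,ma_kL)=\mu_m(L)+k\varepsilon$.
\end{lem}
\begin{proof}
Put $d_i=[\pr_iL:L\cap Y_i]$ for $i=1,3$. These numbers bound the distance from $L$ to
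$\bigoplus(L\cap Y_i)$. The group $\gr_2^+L/(L\cap Y_2)$ embeds in $\pr_1L/(L\cap Y_1)$, so
\begin{equation}\label{4sub}
 \gr_2^+L/(\gr_2^+L\cap\gr_2^-L)\text{ is a subquotient of }\pr_1L/(L\cap Y_1).
\end{equation}

(1) We have $S_r=d_1-v(\det\lambda)$ and $S_{N-r}=d_3-v(\det\lambda)$. So $d_1,d_3$ are bounded,
and so is the first entry of each block of $\mu_m(L)$. This bounds $\|m\|_L$. The quantity
$[\Lambda+\Lambda':\Lambda]$ is the largest partial sum of $\inv(\Lambda,\Lambda')$, and satisfies
the triangle inequality. For $\Lambda=\gr_2^+L$, \eqref{4sub} gives
$[\Lambda+g\Lambda:\Lambda]\leq(c-S_r)+d_1=c+v(\det\lambda)$. This bounds all
$\|\wedge^jg\|_\Lambda$, and gives $\|P_m\|\leq q^c$.

(2) The hypothesis says that $\|\wedge^j(ma_k)\|_L\leq q^{c+k\min(j,r,N-j)}$. The operator
$\wedge^r(ma_k)/\det(\varpi^{-k}\lambda)$ has bounded norm and eigenvalue $1$ on $\wedge^rY_1$. Its
other eigenvalues have positive valuation. So the eigenprojector $\wedge^r\pr_1$ is a polynomial
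in it, of bounded degree and with integral coefficients. Hence $q^{d_1}=\|\wedge^r\pr_1\|_L$ is
bounded. The inverse operator bounds $d_3$ in the same way. The cases $j=1$, $r+1$ and $N-r+1$
now bound $m_1$, $m_2$ and $m_3$.

(3) Write $L=u^+\gr^+L=u^-\gr^-L$, with $u^\pm$ unipotent for the two flags. The conjugates
$(ma_k)u^-(ma_k)^{-1}$ and $(ma_k)^{-1}u^+(ma_k)$ tend to $1$. Hence
$\inv(L,ma_kL)=\inv(\gr^+L,ma_k\gr^-L)$ for large $k$.
\end{proof}

\subsection{Reflections}\label{sec4r}

Suppose that $h(y)\in O_F$. Let $y^*=(\,\cdot\,,y)$, and let $y_i^*$ be its restriction to $Y_i$. For
$\zeta\in O_E^\times$ with $\bar\zeta=-\zeta$, put
\[c_0=\zeta-h(y)/2,\qquad c_i=c_{i-1}+y^*(y_i),\qquad\sigma_\zeta=1+yy^*/c_0.\]
Then $c_3=-\bar c_0$ is a unit and $c_2=-\bar c_1$. The element $\sigma_\zeta$ is unitary, satisfies
$\tau\sigma_\zeta\tau=\sigma_\zeta^{-1}$, and stabilizes every lattice with $y\in L\cap L^\vee$. If
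$c_1\neq0$, it has a Gauss decomposition $\sigma_\zeta=u^-\delta u^+$ in $\U(\bV)$, with blocks
\[\delta_i=1+y_iy_i^*/c_{i-1},\qquad u^+_{ij}=y_iy_j^*/c_i\quad(i<j).\]
We define
\[R_\zeta(m,y)=(m',y')=(m\delta,u^+y),\qquad\text{so that }y_i'=(c_3/c_i)y_i.\]
This pair is strongly regular for all but finitely many $\zeta$: the condition is Zariski open,
and it holds at $\zeta=\infty$. For $r=0$ we have $R_\zeta(g,y)=(g\sigma_\zeta,y)$.

Put $\Theta(t)=((t-g)^{-1}gy_2,y_2)$, and define $\Theta'$ in the same way from $(m',y')$. The
determinant formula for a rank one perturbation gives
\begin{equation}\label{4pencil}
 \frac{P_{m'}}{P_m}=\frac{c_1-\Theta}{c_0},\qquad
 \frac{P_m}{P_{m'}}=\frac{c_0}{c_1}+\frac{\Theta'}{c_3}.
\end{equation}
If $y\in L\cap L^\vee$, then $L=u^-\delta u^+L$, and so
\begin{equation}\label{4gr}
 \gr^+(u^+L)=\gr^+L,\qquad\gr^-(u^+L)=\delta^{-1}\gr^-L.
\end{equation}

\begin{lem}\label{lem4refl}
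We have $O'(m',y';\phi,s)=q^{-nv(c_1)s}O'(m,y;\phi,s)$.
\end{lem}
\begin{proof}
By uniqueness of the Gauss decomposition, $\tau u^+\tau=(u^-)^{-1}$ and
$\tau\delta\tau=\delta^{-1}$. Hence
\[\tau'=(c_3/c_0)\,\delta^{-1}\tau=(c_3/c_0)\,u^+\sigma_\zeta^{-1}\tau(u^+)^{-1}\]
is an involution which inverts $m'$ and fixes $y'$. So $L\mapsto u^+L$ is a bijection between the
two sets of lattices, and $\mu_{m'}(u^+L)=\mu_m(L)$ by \eqref{4gr}. Passing to $(m',y')$ multiplies
$\det(y_i,m_iy_i,\dots)$ by $(c_3/c_i)^{\dim Y_i}(c_i/c_{i-1})^{\dim Y_i-1}$. With $\nu=v(c_1)$,
the numbers $\ell_1,\ell_2,\ell_3,v(\det\lambda)$ thus change by $-\nu,-n\nu,-(r-1)\nu,\nu$, and
$\ell$ is unchanged.
\end{proof}

\begin{rem}\label{rem4gen}
Let $r=0$, and let $(g,y)$ be only regular, with $h(y)\in O_F$. All six quantities of Section
\ref{sec1oi} are unchanged under $g\mapsto g\sigma_\zeta$. For the orbital integrals this is the
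computation above. For the intersection numbers, $\sigma_\zeta$ is an automorphism of the universal
group over $\cZ(y)$, so it fixes $\cZ(y)$ pointwise. By regularity, $\Theta$ has exact denominator
$\det(t-g)$. So by \eqref{4pencil}, for almost all $\zeta$ the eigenvalues of $g\sigma_\zeta$ are
distinct and avoid any given finite set.
\end{rem}

\subsection{The functional equation}

Fix $m$ with separable characteristic polynomial, and let $K=\prod K_i$ be the algebra of
self-adjoint elements of $E[m]$. We use $\pi_i,q_i$ and $Q:\bV\to K$ as in Chapter \ref{sec3},
factor by factor. The inert factors all belong to $g$. By changing the hermitian line at some of
them, we obtain further spaces on which $m$ acts. Every $\xi\in K^\times$ is a value of $Q$ on exactly
one of these spaces, and determines $y$ up to the centralizer of $m$. So we may view
$O(m,y;f)$ and $W_s=O'(m,y;\phi,s)$ as functions of $\xi=Q(y)\in K^\times$. Define
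\[\cS W(\xi)=\sum_{i\text{ inert}}\frac{\log q_i}{\log q}\sum_{k\text{ odd}}
 \min(1,q_i^{-k})\avg_{u\in O_{K_i}^\times}W(\pi_i^ku\xi).\]

\begin{prop}\label{prop4fe}
The function $O'(m,\cdot\,;\phi,0)$ is spherical on $\bV$. If it vanishes on $\bV$, then
\[(1-\omega(w))\,\partial O'(m,\cdot\,;\phi)=-\log q\cdot(\cS W_0)\circ Q.\]
\end{prop}
\begin{proof}
The $\tau$-stable lattices are $L=O_EL_0\,y$, with $L_0\subset K$ an $O_F$-lattice. The condition
$y\in L\cap L^\vee$ reads $1\in L_0$, $\xi\in L_0^\vee$, for the pairing
$\mathrm{Tr}_{K/F}(ab/\mathfrak d)$. The weight is constant on $K^\times$-orbits, and supported on finitely
many of them by Lemma \ref{lem4bound}. Hence
\[W_s(\xi)=\int_{K^\times}\Phi_s(t^{-1},t\xi)\eta_K(t)\|t\|^sd^\times t.\]
Here $\eta_K=\eta\circ\mathrm N_{K/F}$, and $\|t\|$ is the product of the $|t_i|_{K_i}$ over the factors
belonging to $g$. The function $\Phi_s$ is a finite combination of functions
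$\CF_{L_0}\otimes\CF_{L_0^\vee}$. It is fixed by the Fourier transform on $K\times K$ followed by the
exchange of the factors.

For $s$ near $0$, the function $\|\xi\|^{s/2}W_s(\xi)$ lies in $L^2(K)$ and depends holomorphically on
$s$. Let $Z(\chi,s)$ be its integral against $\chi(\xi)|\xi|_K^{1/2}d^\times\xi$, for unitary $\chi$.
This is a double Tate integral of $\Phi_s$. Tate's functional equation gives
\begin{equation}\label{4tate}
 Z(\chi,s)=\gamma(\tfrac12,\chi^{-1}\eta_K\|\cdot\|^{s/2})\,
 \gamma(\tfrac12,\chi^{-1}\|\cdot\|^{-s/2})\,Z(\chi^{-1}\eta_K,s).
\end{equation}
At $s=0$, the right side defines a unitary operator $\cF$ on $L^2(K)$. The product of the two
gamma factors is then the gamma factor of $\chi^{-1}\circ\mathrm N_{K_E/K}$. So Tate's functional
equation for $K_E$ shows that integration along the fibres of $Q$ intertwines $\omega(w)$ with $\cF$;
the value of $\eta_K\circ Q$ accounts for the sign in $\omega(w)$. By duality,
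$\omega(w)(W\circ Q)=(\cF W)\circ Q$ for $W\in L^2(K)$. Since $W_0\circ Q$ is supported on
$\{h(y)\in O_F\}$, the first assertion follows.

Now differentiate \eqref{4tate}. A factor $K_i$ contributes to the logarithmic derivative of the
product of gamma factors only if $i$ is inert and $\chi_i$ is unramified. In that case put $X=\chi_i(\pi_i)$.
From $\gamma(\frac12+s,\chi_i^{-1})=(1-X^{-1}q_i^{-1/2-s})/(1-Xq_i^{-1/2+s})$, the contribution is
\[-\log q_i\sum_{k\text{ odd}}q_i^{-|k|/2}X^{-k}.\]
Multiplication by $X^{-k}$ on unramified characters corresponds to the operator
$W\mapsto q_i^{-k/2}\avg_uW(\pi_i^ku\,\cdot)$. The factor $\|\xi\|^{s/2}$ does not affect the
derivative where $W_0=0$. This gives the second assertion.
\end{proof}

\subsection{The fundamental lemma}

\begin{prop}\label{prop4fl}
For every $f\in\cH_n$ there is a weight $\phi$ such that $O'(m,y;\phi,0)=O(m,y;f)$ for all strongly
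regular pairs and both spaces $V$. If $r=0$, one can take $\phi=f'$.
\end{prop}
\begin{proof}
Let $r=0$. The difference of the two sides is spherical, by Proposition \ref{prop4fe} and because
$\CF_L$ is spherical for $L=L^\vee$. If $h(y)$ is a unit, we may scale $y$ to have $h(y)=1$, and the
difference vanishes by (H1) for $1\otimes f$. It is locally constant in the cyclic vector $y$, so it
is zero by Lemma \ref{lem2unc}.

Let $r>0$, and choose $c$ such that $f$ is supported on $c$-bounded vectors. For large even $k$, define
$f_k\in\cH_N$ by $f_k(\mu+k\varepsilon)=f(\mu)$, and put $\phi_k(\mu)=f_k'(\mu+k\varepsilon)$. Here
functions in $\cH_N$ are extended by zero to $\ZZ^N$. By (H3), $\phi_k$ is supported on $c$-bounded vectors.

Fix $(m,y)$, and apply the case $r=0$ to the space $\bV$, the pair $(ma_k,y)$ and the function $f_k$.
This pair has the same involution $\tau$. The determinant of a cyclic basis of a direct sum is the
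product of those of the summands and of the resultants of their characteristic polynomials. So the
function $\ell$ of \eqref{1fj} for this pair is our $\ell$ minus $kr(n+r)$. By Lemma \ref{lem4bound},
all the sums run over a finite set of lattices independent of $k$, and we obtain
$O'(m,y;\phi_k,0)=O(m,y;f)$ for large $k$.

The identities that we want form a system of linear equations in the values of $\phi$ on $c$-bounded
vectors. Each equation involves finitely many unknowns, and every finite subsystem is solved by some
$\phi_k$. Hence the whole system has a solution.
\end{proof}

\section{Proof of the arithmetic fundamental lemma for $\U_n\times\U_n$}\label{sec5}

We keep the notation of Chapter \ref{sec4}, with $V$ non-split.

\subsection{A vanishing theorem}

\begin{theo}\label{theo5van}
Let $\Err$ be a function of strongly regular pairs $(m,y)$ such that:
\begin{itemize}
\item[(a)] for each $m$, the function $\Err(m,\cdot)$ is locally constant on cyclic vectors, locally
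integrable on $\bV$, and spherical;
\item[(b)] $\Err(R_\zeta(m,y))=\Err(m,y)$ whenever the left side is defined;
\item[(c)] $\|P_m\|$ is bounded on the support of $\Err$.
\end{itemize}
Then $\Err=0$.
\end{theo}
\begin{proof}
For a monic irreducible polynomial $\alpha\neq t$ over $O_E/\varpi$, let $V_\alpha\subset V$ be the
$g$-stable summand whose eigenvalues are units reducing to roots of $\alpha$. It is either
non-degenerate or isotropic. The isotropic summands and the non-unit eigenvalues together span a split
space. Since $V$ is non-split, some $V_\alpha$ is non-degenerate and non-split.

Suppose that $\Err\neq0$. Among the $m$ with $\Err(m,\cdot)\neq0$, consider those for which $\|P_m\|$ is
maximal. Choose one of them, together with a non-split $V_\alpha$, such that $\dim V_\alpha$ is minimal.
By (a) and Lemma \ref{lem2unc}, there is $y$ with
\[\Err(m,y)\neq0,\qquad h(y)\in O_F,\qquad|h(y_\alpha)|\geq1.\]
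Let $(m',y')=R_\zeta(m,y)$ be strongly regular. By (b) and maximality, $\|P_{m'}\|\leq\|P_m\|$.
Multiply both polynomials by the same power of $\varpi$, to get $P,P'\in O_E[t]$ with $\|P\|=1$.

Let $\mathcal R$ be the completion of $O_E[t]$ at $(\varpi,\alpha)$, and $P_\alpha$ the characteristic
polynomial of $g$ on $V_\alpha$. Then $P/P_\alpha$ is a unit of $\mathcal R$. The contribution of $V_\alpha$
to $\Theta$ is a fraction $A_\alpha/P_\alpha$ with
\[\deg A_\alpha<\deg P_\alpha,\qquad A_\alpha(0)=-h(y_\alpha)P_\alpha(0).\]
The rest of $\Theta$ lies in $\mathcal R[1/\varpi]$. By the first identity of \eqref{4pencil}, $P'$ is
congruent modulo $P_\alpha\mathcal R[1/\varpi]$ to $A_\alpha$ times a unit of $\mathcal R$. Since
$\mathcal R/P_\alpha=O_E[t]/P_\alpha$ is torsion free, it follows that $A_\alpha\in O_E[t]$, and that
\[(P,P')=(P_\alpha,A_\alpha)\quad\text{in }\mathcal R.\]
Now $A_\alpha(0)$ is a unit. So $A_\alpha$ is nonzero modulo $\varpi$, and for degree reasons it vanishes
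there to a lower order at $\alpha$ than $P_\alpha$. The same is then true of $P'$. Hence $\|P'\|=1$, and
the space $V'_\alpha$ attached to $m'$ has smaller dimension than $V_\alpha$.

Up to a unit, the Gram determinant of $O_E[g]y_\alpha$ is the Hankel determinant of $A_\alpha/P_\alpha$,
which is the resultant of $P_\alpha$ and $A_\alpha$. Its valuation is therefore the $O_E$-length of
$\mathcal R/(P,P')$. This length is odd, since $V_\alpha$ is non-split. By the second identity of
\eqref{4pencil}, the same length is the valuation of a Gram determinant of $V'_\alpha$. So $V'_\alpha$ is
non-split, which contradicts the minimality.
\end{proof}

\subsection{Degenerate intersection numbers}

Fix $f\in\cH_n$. Adding $\cE^{2r}$ embeds $\cN$ in $\cN(\bV)$. Consider triples
$(z,z',\mathbf z)\in\cN\times\cN\times\cN(\bV)$ related by bounded isogenies. On the generic fibre they have
Tate lattices $\Lambda,\Lambda'\subset V^+$ and $L\subset Y_1\oplus V^+\oplus Y_3$. For a lattice
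$A\subset Y_1$ with $\lambda A\subset A$, put
\[\cY_A=\hor{\,\CF(L\cap Y_1=A=\lambda\,\pr_1L,\ \gr_2^-L=\Lambda)\cdot f(\gr_2^+L,\Lambda')\,},\]
and define
\[\Int(m,y;f)=\sum_A\chi\bigl(\cY_A\Lt\cO_{\Gamma_g\times\cN(\bV)}\Lt\cO_{\cN\times\cN\times\cZ(y)}\bigr).\]
On the support of $\cY_A$, the third group is related to $X\times((A\oplus A^\vee)\otimes\cE)$ by an
isogeny bounded independently of $A$. Where $y$ lifts, we therefore have $\varpi^ky_1\in A$,
$\varpi^ky_3\in A^\vee$ and $z\in\cZ(\varpi^ky_2)$, for a fixed $k$. So the sum is finite and the supports
are proper schemes. For $r=0$ we recover $\Int(g,y;f)$, by Proposition \ref{prop2int}(1).

Suppose that $n$ is even. The push-forward of $\sum_A\cY_A\Lt\cO_{\cN\times\cN\times\cZ(y)}$ to
$\cN\times\cN$ is supported on $\cI\cap(\cZ(\varpi^ky_2)\times\cN)$. By Lemma \ref{lem2dim}, its cycle in
dimension $n-1$ is determined on the generic fibre. So (G2) and Lemma \ref{lemA} give
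\begin{equation}\label{5even}
 \Int(m,y;f)=\chi(\hor{c_{\lambda,y}}\Lt\cO_{\Gamma_g}),\qquad
 c_{\lambda,y}(\Lambda,\Lambda')=\sum_Lf(\gr_2^+L,\Lambda').
\end{equation}
Here $L$ runs over the self-dual lattices with $y\in L$, $L\cap Y_1=\lambda\,\pr_1L$ and $\gr_2^-L=\Lambda$.

\begin{prop}\label{prop5geo}
Assume that $r=0$ or that $n$ is even.

(1) The function $\Int(m,\cdot\,;f)$ is locally constant on cyclic vectors, locally integrable, and
supported on $\{h(y)\in O_F\}$. It satisfies $(1-\omega(w))\Int(m,\cdot\,;f)=(\cS O(m,\cdot\,;f))\circ Q$.

(2) We have $\Int(R_\zeta(m,y);f)=\Int(m,y;f)$.

(3) The norm $\|P_m\|$ is bounded on the support of $\Int(\,\cdot\,;f)$.
\end{prop}
\begin{proof}
(1) Let $Z$ be the disjoint union over $A$ of the intersections of the support of $\cY_A$ with
$\Gamma_g\times\cN(\bV)$. The centralizer of $m$ acts on $Z$, compatibly with the sheaves $\cY_A$. It has
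finitely many orbits on the lattices $A$. Let $\Xi$ be a sufficiently small cocompact lattice in this
torus. By Lemma \ref{lem2fix}, $\Xi$ acts freely on $Z$, and the quotient is proper with finite generic
fibre. By Lemma \ref{lemA}, the class $\sum_A\cY_A\Lt\cO_{\Gamma_g\times\cN(\bV)}$ is a finite combination of
$\Xi$-orbits of horizontal curves, complete vertical curves and closed points.

Closed points have intersection number zero with a divisor. So
$\Int(m,y;f)=\sum_{\gamma\in\Xi}\Phi(\gamma y)$, where $\Phi$ is a finite combination of functions as in (G3)
and of functions $I_L$ as in Theorem \ref{theo3cm}. On a compact set of $y$, the number of nonzero terms
is bounded by a polynomial in the $\ord Q_i(y)$ with $i$ not inert. Hence the sum is locally finite on
cyclic vectors and converges locally in $L^1$. The vertical curves are killed by $1-\omega(w)$.

By Lemma \ref{lem2fix} and (G2), the geometric points of the generic fibre of $Z$ are indexed by an inert
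$i$, one of $[K_i:F]$ embeddings, and a self-dual lattice $L$ in the space obtained from $\bV$ by changing
its $i$-th line $V_i$ to $V_i^+$. By transversality, such a point has multiplicity $f(\mu_m(L))$. Write
$y=(y_i,y^i)$ with $y_i\in V_i$ for the rest of this paragraph. Summing \eqref{3defect}, we get
\[(1-\omega(w))\Int(m,y;f)=\sum_{i\text{ inert}}\frac{\log q_i}{\log q}\cdot\frac1{1-q_i^{-2}}
 \int_{V_i^+}\frac{O(m,(u,y^i);f)}{|Q(y_i)-Q(u)|_{K_i}}\,du.\]
The number $k=\ord Q(u)-\ord Q(y_i)$ runs through the odd integers. The corresponding shell has volume
$(1-q_i^{-2})q_i^{-k}|Q(y_i)|_{K_i}$, and the denominator on it is $\max(1,q_i^{-k})|Q(y_i)|_{K_i}$. So the
right side is $\cS O$.

(2) For $r=0$, see Remark \ref{rem4gen}. For $n$ even, use \eqref{5even}. Over the generic fibre of
$\cZ(\varpi^ky_2)$ we have $y_2\in V^+$, so $u^+$ and $\delta$ act on $Y_1\oplus V^+\oplus Y_3$ by the same
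formulae. By \eqref{4gr}, the bijection $L\mapsto u^+L$ shows that
$c_{\lambda\delta_1,y'}(\delta_2^{-1}\Lambda,\Lambda')=c_{\lambda,y}(\Lambda,\Lambda')$. Thus the automorphism
$\delta_2^{-1}\times1$ of $\cN\times\cN$ carries $\hor{c_{\lambda,y}}$ to $\hor{c_{\lambda\delta_1,y'}}$. It
also carries $\Gamma_g$ to $\Gamma_{g\delta_2}$.

(3) Let $f$ be supported on $c$-bounded vectors. An $\FF$-point $(z,gz,\mathbf z)$ of the support of $\cY_A$
lifts to the generic fibre, by flatness. There $[\Lambda:\Lambda\cap\Lambda']\leq c+v(\det\lambda)$ by
\eqref{4sub}. The group with Tate lattice $\Lambda\cap\Lambda'$ maps to $X$ and to $X'$, and has the same
signature. Hence the Dieudonn\'e lattices $M$ and $gM$ have a common sublattice of colength at most
$c+v(\det\lambda)$. As in Lemma \ref{lem4bound}, we get $\|P_m\|\leq q^c$.
\end{proof}

\subsection{The comparison}

\begin{theo}\label{theo5afl}
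Assume that $r=0$ or that $n$ is even, and let $f,\phi$ be as in Proposition \ref{prop4fl}. For all
strongly regular $(m,y)$,
\[\partial O'(m,y;\phi)=-\Int(m,y;f)\cdot\log q.\]
\end{theo}
\begin{proof}
Put $\Err=\Int+\partial O'/\log q$. By Proposition \ref{prop4fl}, we have $W_0=O(m,\cdot\,;f)$ on $K^\times$,
and this function vanishes on the non-split space $\bV$. By Propositions \ref{prop4fe} and
\ref{prop5geo}(1), the two defects cancel, and $\Err$ satisfies condition (a) of Theorem \ref{theo5van}.
Condition (b) follows from Proposition \ref{prop5geo}(2) and Lemma \ref{lem4refl}, since $O'$ vanishes at
$s=0$. Condition (c) follows from Proposition \ref{prop5geo}(3) and Lemma \ref{lem4bound}(1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo1fj}]
Both sides vanish unless $h(y)\in O_F$. By Remark \ref{rem4gen}, we may then assume that $(g,y)$ is
strongly regular. Apply Theorem \ref{theo5afl} with $r=0$ and $\phi=f'$.
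\end{proof}

\section{Proof of the arithmetic fundamental lemma for $\U_{n-1}\times\U_n$}\label{sec6}

To prove Theorem \ref{theo1b} for $f$, it is enough to find \emph{some}
$\phi\in\cH_{n-1}\otimes\cH_n$ such that
\begin{equation}\label{6goal}
 O'_B(g,y;\phi,0)=O_B(g,y;f),\qquad\partial O'_B(g,y;\phi)=-\Int_B(g,y;f)\log q,
\end{equation}
where the first identity holds on both spaces and the second on the non-split one. Indeed, (H1) and (H2)
then force $\phi=f'$.

\subsection{The case where $n$ is even}

Take $r=(n-2)/2$, which is the Witt index of a hermitian space of dimension $n-1$. Choose dual bases
$x_i,x_i^*$ of $Y_1,Y_3$. Given $\nu=(\nu_1\geq\dots\geq\nu_r\geq0)$, choose
$\lambda=\mathrm{diag}(\lambda_i)$ with $v(\lambda_i)=\nu_i$, such that the $2r$ numbers
$\lambda_i,\bar\lambda_i^{-1}$ are distinct. Let $\mathscr A$ be a set of representatives for the lattices
$A\subset Y_1$ with $\lambda A\subset A$, modulo the matrices $\mathrm{diag}(\varpi^{a_i})$. It is finite.
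For self-dual lattices $\Lambda_1,\Lambda_2$ in the split space $W$ of dimension $n-1$, let
$f_\lambda(\Lambda_1,\Lambda_2)$ be the number of self-dual lattices $L\subset Y_1\oplus W\oplus Y_3$ with
\[L\cap Y_1=\lambda\,\pr_1L\in\mathscr A,\qquad\gr_2^-L=\Lambda_1,\qquad\gr_2^+L=\Lambda_2.\]

\begin{lem}\label{lem6span}
As $\nu$ varies, the functions $f_\lambda$ span $\cH_{n-1}$.
\end{lem}
\begin{proof}
Let $L$ contribute, put $A=L\cap Y_1$, and let the partition $\mu$ be the type of
$\Lambda_2/(\Lambda_1\cap\Lambda_2)$. By \eqref{4sub}, this module is a subquotient of $\lambda^{-1}A/A$. So
$|\mu|\leq|\nu|$. If equality holds, then $\mu$ is the type of $\lambda^{-1}A/A$, and $\mu\geq\nu$ because
elementary divisors dominate eigenvalues.

The type $\mu=\nu$ occurs. Choose dual bases $u_i,u_i^*$ of two maximal isotropic subspaces of $W$. Take
for $L$ the sum of the lattice spanned by the $x_i$ and the $u_i+\varpi^{-\nu_i}x_i$, its dual in the span of
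the $x_i^*,u_i^*$, and a self-dual lattice in the remaining line. Hence the $f_\lambda$ are triangular with
nonzero diagonal, if we order partitions by size and then by reverse dominance.
\end{proof}

Fix $f_2\in\cH_n$, and let $\phi$ be a weight attached to $f_2$ by Proposition \ref{prop4fl}. We prove
\eqref{6goal} for $f_\lambda\otimes f_2$. By Remark \ref{rem4gen}, we may assume that $m=(\lambda,g,\lambda^{*-1})$
has separable characteristic polynomial. For $j,j'\in\ZZ^r$ put
\[y(j,j')=\sum\varpi^{j_i}x_i+y+\sum\varpi^{j'_i}x_i^*.\]
The pair $(m,y(j,j))$ is strongly regular. Its involution $\tau$ is independent of $j$: it exchanges $x_i$
with $x_i^*$, and is the involution of $(g,y)$ on $V$.

Consider the three sums over lattices $O(m,y(j,j);f_2)$, $c_{\lambda,y(j,j)}$ and $O'(m,y(j,j);\phi,s)$. In
the first two, group the lattices into orbits of $a\in\ZZ^r$, acting on $Y_1,Y_2,Y_3$ by
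$(\varpi^a,1,\varpi^{-a})$. In the third, use $(\varpi^a,1,\varpi^a)$. The weights, $\ell_2$ and the parity of
$\ell$ are independent of $a$ and $j$. So each sum takes the form
\[\sum_{a\in\ZZ^r}\Phi(j-a,j+a).\]
Here $\Phi(j,j')$ is a sum over finitely many representatives $L$. They are subject to $y(j,j')\in L$ in the
first two cases, and to $y(j,j)\in L$, $y(j',j')\in L^\vee$ in the third. The function $\Phi$ vanishes when
one of its $2r$ arguments is very negative, and does not depend on an argument which is large. Therefore,
applying the difference operator in each of $j_1,\dots,j_r$ gives $2^r\Phi(\infty,\infty)$ when all $j_i$
are large.

In $\Phi(\infty,\infty)$ the condition is $y\in L\cap L^\vee$, that is, $L=O_Ey\oplus L'$ with
$L'\subset Y_1\oplus W\oplus Y_3$. The first sum thus gives $O_B(g,y;f_\lambda\otimes f_2)$. The second
gives the function $c$ of Proposition \ref{prop2int}(2) for $f_\lambda\otimes f_2$. By \eqref{5even}, the
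differences of $\Int(m,y(j,j);f_2)$ therefore give $2^r\Int_B(g,y;f_\lambda\otimes f_2)$.

In the third sum, put $\Lambda=\gr_2^+L'$. Then $\gr_2^-L'=\tau\Lambda$ and $\ell_2(L)=\ell(\hat\Lambda)$, and
the middle block of $\mu_m(L)$ is $\inv(\hat\Lambda,g\tau\hat\Lambda)$. By the proof of Lemma \ref{lem4bound}(1),
$\mu_m(L)$ and $\inv(\Lambda,\tau\Lambda)$ lie in finite sets depending only on $\lambda$ and $\phi$. Fix
$\Lambda$ and the two outer blocks of $\mu_m(L)$, and sum $(-1)^{\ell-\ell_2}$ over the orbits of lattices $L'$.
The result does not involve $g$, and it is invariant under $\GL(W^\tau)$. So it depends only on
$\inv(\Lambda,\tau\Lambda)$. Hence $\Phi(\infty,\infty)=O'_B(g,y;\phi_\lambda,s)$ for a function
$\phi_\lambda\in\cH_{n-1}\otimes\cH_n$ which is independent of $g$ and of $V$.

Taking these differences in Proposition \ref{prop4fl} and Theorem \ref{theo5afl} gives \eqref{6goal} for
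$f_\lambda\otimes f_2$ and $\phi_\lambda$. By Lemma \ref{lem6span}, Theorem \ref{theo1b} holds for even $n$.

\subsection{The case where $n$ is odd}

We reduce to the dimension $n+1$. Let $f=f_1\otimes f_2$, and let $k>0$ be even and larger than all entries
in the support of $f_1$. Define $f_3\in\cH_{n+1}$ by $f_3(k,\mu,-k)=f_1(\mu)$, and by zero if the first entry is
not $k$. By (H3), $f_3'$ is supported on vectors with first entry at most $k$. Put $\phi_1(\mu)=f_3'(k,\mu,-k)$.

Let $\tilde V=V\perp E\tilde y$ with $h(\tilde y)=1$. Choose $d\in E$ with $d\bar d=1-\varpi^{-2k}$. Let
$a\in\U(\tilde V)$ be the identity on $W=y^\perp\subset V$, with
\[a\tilde y=d\tilde y+\varpi^{-k}y,\qquad ay=\varpi^{-k}\tilde y-\bar dy.\]
Extend $g$ and $\tau$ to $\tilde V$ by fixing $\tilde y$, and put $\tilde g=ag^{-1}$. Both $g\tau$ and $a\tau$ are
involutions, and $\tilde g\cdot g\tau=a\tau$. Moreover,
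\[\det(\tilde y,\tilde g\tilde y,\dots,\tilde g^n\tilde y)=\pm\varpi^{-kn}\det(y,g^{-1}y,\dots,g^{1-n}y).\]
So $(\tilde g,\tilde y)$ is regular, its involution is $g\tau$, and its function $\ell$ takes the value
$\ell(L)-kn$ on $L\oplus O_E\tilde y$.

Let $L_1,L_2\subset V$ be lattices such that $\inv(L_2\oplus O_E\tilde y,a(L_1\oplus O_E\tilde y))$ has entries in
$[-k,k]$. The off-diagonal blocks of $\varpi^ka^{\pm1}$ show that $y\in L_i\cap L_i^\vee$. Hence
$L_i=\hat\Lambda_i$ with $\Lambda_i\subset W$, and the invariant is $(k,\inv(\Lambda_2,\Lambda_1),-k)$. It follows that
\begin{align*}
 O_B(\tilde g,\tilde y;f_2\otimes f_3)&=O_B(g,y;f_1\otimes f_2),\\
 O_B'(\tilde g,\tilde y;f_2'\otimes f_3',s)&=q^{-kns}O'_B(g,y;\phi_1\otimes f_2',s).
\end{align*}

Let $V$ be non-split, and pull back $\hor{f_3}$ along the map $\cN^2\to\cN(\tilde V)^2$, $(z,z')\mapsto(z,az')$.
On the support of the result, $\varpi^ka$ lifts to a homomorphism $X'\times\cE\to X\times\cE$. Its off-diagonal
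blocks show that $y$ lifts to both $X$ and $X'$. So we get a class $\cK_1$ supported on the isogeny space of
$W$. Its generic multiplicity is $f_1$, because the period hyperplanes of $\tilde y$ and $a\tilde y$ are
transversal. Proposition \ref{prop2int}(3), applied in both dimensions, and the projection formula give
\[\Int_B(\tilde g,\tilde y;f_2\otimes f_3)=\chi\bigl(\cK_1\Lt(i\times gi)^*\hor{f_2}\bigr)=\Int_B(g,y;f_1\otimes f_2).\]
Now (H1) and the even case, for $f_2\otimes f_3$, give \eqref{6goal} for $f_1\otimes f_2$ and
$\phi_1\otimes f_2'$. This completes the proof of Theorem \ref{theo1b}.\qed

\section{Appendix: Intersections on formal schemes}\label{secA}

Formal schemes are formally locally of finite type over $\breve O$. We write $G(Y)$ for the rational
Grothendieck group of coherent sheaves supported on $Y$. If $\dim Y\leq d$, the \emph{cycle in dimension $d$}
of a class in $G(Y)$ is the collection of its lengths at the $d$-dimensional primes of the affine rings of $Y$.

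Let $Z$ be a proper $\varpi$-adic formal scheme with finite generic fibre. It is the union of a closed
subscheme on which $\varpi$ is nilpotent and a finite flat one. So it is the completion of a proper scheme,
and $G(Z)$ has the usual filtration $F_j$ by the dimension of supports.

\begin{lem}\label{lemA}
Let $\mathfrak X\subset\mathfrak W$ be a regular closed immersion of codimension $c$, and $Y\subset\mathfrak W$ closed of
dimension at most $d$. Assume that $Z=Y\cap\mathfrak X$ is as above. For $\cF\in G(Y)$, the class
$\cF\Lt\cO_{\mathfrak X}$ lies in $F_{d-c}G(Z)$. Modulo $F_{d-c-1}G(Z)$, it depends only on the cycle of $\cF$ in
dimension $d$. If a group $\Xi$ acts on these data, freely on $Z$, and $Z/\Xi$ is as above, the same holds
in $G(Z/\Xi)$.
\end{lem}
\begin{proof}
Let $\mathcal J$ be the ideal of $\mathfrak X$, and let $\cF$ be a sheaf. Then $\gr_{\mathcal J}\cF$ is a coherent sheaf on
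the restriction $\mathbf N$ of the normal bundle to $Z$. Tensor the extended Rees module of $\cF$, in the derived
sense, with $\cO_{\mathfrak X}[t]$ over the extended Rees algebra. The homology sheaves are coherent over
$\cO_Z[t]$, so the derived fibres at $t=1$ and $t=0$ have the same class in $G(Z)$. Hence
$\cF\Lt\cO_{\mathfrak X}$ is the pull-back of $\gr_{\mathcal J}\cF$ along the zero section of $\mathbf N$.

The sheaf $\gr_{\mathcal J}\cF$ has dimension at most $d$. Its cycle is the specialization to the normal cone of
the cycle of $\cF$, which can be checked on affine rings \cite[\S5.2]{Fu98}. Finally, pull-back along the zero
section is inverse to flat pull-back $G(Z)\to G(\mathbf N)$. By the Riemann--Roch theorem
\cite[\S\S18.3, 20.1]{Fu98}, it maps $F_jG(\mathbf N)$ onto $F_{j-c}G(Z)$. In the equivariant case, $\mathbf N$,
$\gr_{\mathcal J}\cF$ and the homology sheaves descend to $Z/\Xi$, and the same argument applies.
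\end{proof}

\end{document}
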